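\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks[4]
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Stable Planar Ginzburg--Landau Solutions with a Zero]
{Classification of Stable Entire Solutions with a Zero for the Planar Ginzburg--Landau Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable entire solution $u\colon\R^2\to\R^2$ of $-\Delta u=u(1-|u|^2)$ that vanishes at some point is a radial vortex of degree $\pm1$. Nothing is assumed about the energy of $u$ or its behavior at infinity. It follows that all vortex lattices and vortex rows have infinite Morse index, and that the interior zeros of stable critical points in a planar domain are simple standard vortices for small $\varepsilon$, with no bound on the energy. The main difficulty is that stability does not imply any decay, so integral identities on the whole plane are unavailable. We first prove a sharp Schwarz lemma: the mean of $|u|^2$ over a circle centered at a zero is at most its value for the radial vortex. We then test stability with two fields attached to that zero and show that the deficit in the Schwarz lemma outweighs every error term. The proof uses no computer verification.
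\end{abstract}

\maketitle

\section{Introduction}
Vortices in superfluids and superconductors are modeled by the zeros of critical points of
\[
 \mathcal E_\varepsilon(v;\mathcal O)=\int_{\mathcal O}\Bigl(\frac12|\nabla v|^2+\frac{(1-|v|^2)^2}{4\varepsilon^2}\Bigr)\dd x,
 \qquad v\colon\mathcal O\subset\R^2\to\R^2\simeq\mathbb C .
\]
Bethuel, Brezis, and H\'elein \cite{BBH} showed that, for minimizers with fixed $S^1$-valued boundary data and small $\varepsilon$, all vortices have degree $\pm1$. For critical points that are only stable, Serfaty \cite{Serfaty} showed that stability passes to the limiting vortex configuration when the energy is $O(|\log\varepsilon|)$.

At the scale $\varepsilon$, a vortex is described by a solution of
\begin{equation}\label{eq:GL}
 -\Delta u=u(1-|u|^2)\quad\text{in }\R^2
\end{equation}
that has a zero. The basic example is $U(re^{i\theta})=f(r)e^{i\theta}$, where $f$ is the unique increasing solution of
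\begin{equation}\label{eq:f}
 f''+\frac{f'}r-\frac f{r^2}+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1;
\end{equation}
see \cite{CEQ,HH}. By a \emph{standard vortex} we mean a map $x\mapsto OU(x-a)$ with $O\in O(2)$ and $a\in\R^2$. A solution $u$ is \emph{stable} in an open set $\mathcal O$ if
\[
 Q_u(\zeta):=\int\bigl(|\nabla\zeta|^2-(1-|u|^2)|\zeta|^2+2(u\cdot\zeta)^2\bigr)\dd x\geq0
 \qquad\forall\,\zeta\in C_c^\infty(\mathcal O;\R^2).
\]
Its \emph{Morse index} is the supremum of the dimensions of the spaces of test fields on which $Q_u$ is negative definite. Standard vortices are stable \cite{Mironescu95,OS,DFK}, whereas the radial vortices of higher degree are not \cite{OS}.

Brezis, Merle, and Rivi\`ere \cite[Problem~4]{BMR} asked whether every nonconstant locally minimizing solution of \eqref{eq:GL} is a standard vortex. The answer came in two steps. Sandier \cite{Sandier} derived $\int(1-|u|^2)^2<\infty$ from minimality, and Mironescu \cite{Mironescu96} completed the classification within that class. Without a variational hypothesis there are other solutions in this class, and Chen, Liu, Wei, and Yang \cite{CLWY} found a nonradial one.

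Very recently, Liu and Zhao \cite[Theorem~1.1]{LZ} proved that a nonconstant stable solution satisfying
\begin{equation}\label{eq:limit}
 |u(x)|\to1\qquad\text{as }|x|\to\infty
\end{equation}
is a standard vortex. They test stability with the translation modes of $U$ composed with $U^{-1}\circ u$, apply Plancherel's theorem to the Hopf differential, and check the resulting sign conditions by interval arithmetic. Their argument needs precise decay at infinity. This comes from \eqref{eq:limit} through the finiteness of the potential energy, proved by Chen, Wei, Yan, and Yang \cite{CWYY}; see also \cite{LYYYZ}.

Sandier's step has no analogue for stable solutions. The plane waves
\begin{equation}\label{eq:waves}
 u(x)=\sqrt{1-|k|^2}\,e^{ik\cdot x},\qquad 0<|k|^2\leq\tfrac13,
\end{equation}
are stable and violate \eqref{eq:limit}. Nor is \eqref{eq:limit} known in advance for a blow-up limit of stable critical points of large energy. Vortices immersed in a uniform flow, vortex rows, and periodic or disordered arrays of vortices are therefore all outside the existing theory. This leaves the following question:
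\begin{equation*}
 \mbox{\bf Is every stable solution of \eqref{eq:GL} with a zero a standard vortex?}
\end{equation*}
We show that it is.

\begin{theorem}\label{thm:main}
Let $u\in C^\infty(\R^2;\R^2)$ be a stable solution of \eqref{eq:GL}, and suppose that $u(a)=0$ for some $a\in\R^2$. Then $u(x)=OU(x-a)$ for some $O\in O(2)$.
\end{theorem}

Since there is no hypothesis at infinity, the theorem has a local form.

\begin{corollary}\label{cor:local}
For all $R,\eta>0$ there is $K>R$ with the following property. If $u$ is a stable solution of $-\Delta u=u(1-|u|^2)$ in $B_K$ and $|u(0)|\leq1/K$, then $\|u-OU\|_{C^2(B_R)}<\eta$ for some $O\in O(2)$. Moreover, $u$ has exactly one zero in $B_R$, and this zero is nondegenerate.
\end{corollary}

After scaling, this applies to any stable critical point of $\mathcal E_\varepsilon(\cdot\,;\mathcal O)$, whatever its energy and boundary condition. Each zero at distance at least $K\varepsilon$ from $\partial\mathcal O$ is simple, has degree $\pm1$, and is at distance at least $R\varepsilon$ from all the others.

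\begin{corollary}\label{cor:entire}
The following statements hold.
\begin{enumerate}
\item There is a universal $\delta_0>0$ such that every stable solution of \eqref{eq:GL} is a standard vortex or satisfies $|u|\geq\delta_0$ in $\R^2$.
\item If a solution $u$ of \eqref{eq:GL} has a zero and $|u|$ is invariant under a nonzero translation, then $u$ has infinite Morse index.
\item Let $c\neq0$, and let $\psi$ be a Gross--Pitaevskii traveling wave, that is, $ic\partial_1\psi+\Delta\psi+(1-|\psi|^2)\psi=0$ in $\R^2$ and $|\psi|\to1$ at infinity. If $\psi$ has a zero, then its Morse index for the action is at least one.
\end{enumerate}
\end{corollary}

In particular, the waves of index at most one constructed in \cite{BR,GLQW} have index exactly one whenever they contain a vortex. Theorem~\ref{thm:main} also gives a new proof of the theorem of Liu and Zhao; see Remark~\ref{rem:LZ}. We do not classify the stable solutions without zeros. Whether they are all plane waves or constants remains open.

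The proof starts from a Schwarz lemma, which needs no stability and holds in every target dimension.

\begin{theorem}\label{thm:schwarz}
Let $u\in C^\infty(\R^2;\R^n)$ solve \eqref{eq:GL} with $u(0)=0$. Then
\begin{equation}\label{eq:schwarz}
 \frac1{2\pi}\int_0^{2\pi}|u(re^{i\theta})|^2\dd\theta\leq f(r)^2\qquad\forall\,r>0.
\end{equation}
\end{theorem}

\noindent{\bf Remark}: The estimate is sharp, and it fails pointwise; see Remark~\ref{rem:sharp}.
\medskip

We now describe how Theorem~\ref{thm:schwarz} is used. A test field that proves Theorem~\ref{thm:main} should reduce to a translation mode when $u=U$, as in \cite{LZ}. It should also have finite second variation whatever $u$ does far from its zero. We meet both requirements by splitting each translation mode into a vector of fixed direction and a phase rotation:
\[
 \partial_2U=i(f'e_1+\beta x_1U),\qquad -\partial_1U=i(f'e_2+\beta x_2U),\qquad \beta=\frac1{r^2}-\frac{f'}{rf}.
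\]
Our test fields are $i(f'Le_j+c\beta x_ju)$, where the matrix $L$ and the number $c$ are chosen at the end. The freedom in $L$ lets us treat both orientations and degenerate zeros together. The sum of the two second variations contains no derivative of $u$. It is bounded by a weighted distance from $m=u/f$ to a fixed first harmonic, plus a term due to the anisotropy of $L$, minus a weighted deficit in \eqref{eq:schwarz}.

To compare these terms we use the equation for $m$ and a Fourier decomposition in $\theta$. Division by the radial solution, combined with a Pohozaev identity, goes back to Mironescu \cite{Mironescu96}, and Fourier decomposition is the usual tool for the stability of $U$ \cite{Mironescu95,DFK}. The modes of order at least two are controlled by their angular energy. The first harmonics are controlled by a Poincar\'e inequality in the radial variable. The mean is controlled by its ordinary differential equation, whose initial data vanish because $u(0)=0$. The constants matter, so we need explicit bounds on $f$. Barriers for radial profiles also appear in \cite{DLMWY,LZ}. We apply them to $rf'/f$, and the resulting polynomial inequalities can be checked by hand.

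Section~\ref{sec:schwarz} proves Theorem~\ref{thm:schwarz}. Section~\ref{sec:profile} concerns only the profile $f$ and constructs the weights. Section~\ref{sec:stable} proves Theorem~\ref{thm:main} and its corollaries.

\bigskip
\noindent
\textbf{Notation}: $B_r$ is the open disk of radius $r$ about the origin, $e_r=x/|x|$, and $J$ is the rotation by $\pi/2$. We write $\av{\cdot}$ for the mean over $\theta$ at fixed $r$, and set $\av{v,w}=\av{v\cdot w}$ and $\|v\|^2=\av{v,v}$. A dot denotes $r\partial_r$, and $\dd t=\dd r/r$. Radial integrals without limits are over $0<r<\infty$. All decimals are exact rational numbers.

\section{A Schwarz lemma}\label{sec:schwarz}

We use the following properties of $f$ from \cite{CEQ,HH}: $0<f<1$ and $f'>0$ on $(0,\infty)$, the quotient $f(r)/r$ extends to a smooth positive even function, and
\begin{equation}\label{eq:f-infinity}
 1-f^2=r^{-2}+O(r^{-4}),\qquad f'=O(r^{-3})\qquad\text{as }r\to\infty.
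\end{equation}
By \eqref{eq:f}, also $f''=O(r^{-4})$. The next bound is classical; see \cite{Brezis84}.

\begin{lemma}\label{lem:bound}
If $-\Delta u=u(1-|u|^2)$ in $B_R$, then $|u(0)|^2\leq1+CR^{-2}$ with $C$ universal. In particular, entire solutions satisfy $|u|\leq1$.
\end{lemma}

\begin{proof}
The function $v=|u|^2-1$ satisfies $\Delta v\geq2v^2$ where $v>0$. Compare it with the supersolution $CR^2(R^2-|x|^2)^{-2}$.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $u$ solve \eqref{eq:GL} and set $S=\|u\|^2$. Wherever $r>0$ and $S>0$,
\begin{equation}\label{eq:logS}
 \Delta\log S\geq S-\frac2{r^2S}\int_0^r(2S-S^2)\,\rho\dd\rho .
\end{equation}
Equality holds when $u=U$.
\end{lemma}

\begin{proof}
Put $h=1-|u|^2$. Multiplying \eqref{eq:GL} by $u$ and by $r^2u_r$, and averaging, gives
\[
 \tfrac12\Delta S=\|u_r\|^2+r^{-2}\|u_\theta\|^2-\av h+\av{h^2},
 \qquad
 \bigl(r^2\|u_r\|^2-\|u_\theta\|^2\bigr)'=\tfrac12r^2\av{h^2}'.
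\]
We integrate the second identity from $0$ and use it to eliminate $u_\theta$ from the first:
\[
 \tfrac12\Delta S=2\|u_r\|^2+\frac1{r^2}\int_0^r\av{h^2}\rho\dd\rho+\tfrac12\av{h^2}-\av h .
\]
Now \eqref{eq:logS} follows from $4S\|u_r\|^2\geq S'^2$ and $\av{h^2}\geq(1-S)^2$. Both are equalities for $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schwarz}]
Since $u(0)=0$, the quotient $v=S/f^2$ is a smooth radial function on $\R^2$. Suppose that $\kappa:=\sup v>1$. This supremum is attained, because $S\leq1$ and $f\to1$. We have
\[
 2S-S^2\leq\kappa(2f^2-f^4).
\]
Indeed, where $S\leq f^2$ this follows from the monotonicity of $s(2-s)$ on $[0,1]$. Elsewhere it follows from $S\leq\kappa f^2$ and $2-S\leq2-f^2$.

Subtract from \eqref{eq:logS} the equality for $f^2$, and use $\int_0^r(2f^2-f^4)\rho\dd\rho\leq r^2f(r)^2$. On the open set $\{v>1\}$ this gives
\[
 \Delta\log v\geq(v-1)f^2-2\Bigl(\frac\kappa v-1\Bigr).
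\]
Thus $\phi=\log(\kappa/v)\geq0$ satisfies $\Delta\phi\leq C\phi-(v-1)f^2$ there, and it vanishes at a point. By the strong maximum principle it vanishes near that point. Then $(\kappa-1)f^2\leq0$ on an open set, which is impossible.
\end{proof}

\begin{remark}\label{rem:sharp}
Equality holds in \eqref{eq:schwarz} for $U$. The pointwise bound $|u(x)|\leq f(|x|)$ is false: by \eqref{eq:f-infinity}, the solution $(\tanh(x_1/\sqrt2),0)$ violates it far out on the $x_1$-axis.
\end{remark}

\section{The radial profile}\label{sec:profile}

\subsection{Bounds for the logarithmic derivative}

Define the smooth even functions
\[
 X=\frac{rf'}f>0,\qquad \xi=1-X,\qquad \beta=\frac{\xi}{r^2},\qquad g=-\frac{X'}r,\qquad N=r^2g=-\dot X .
\]
Equation \eqref{eq:f} is the first of the following identities, and the last one is obtained by differentiating it:
\begin{equation}\label{eq:system}
 f^2=1-g-(1+X)\beta,\qquad \dot f=Xf,\qquad \dot\beta=g-2\beta,\qquad \dot g=2(1+X)^2\beta-2X .
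\end{equation}

\begin{lemma}\label{lem:region}
For $r>0$ we have $X<1$, and the functions $P=X/\beta$ and $z=g/(X\beta)$ satisfy
\begin{equation}\label{eq:region}
 P_-:=\frac{1+7X}{1+X}\leq P\leq P_+:=\frac{1+15X}{1+3X},
 \qquad 2\leq z\leq z_+:=\frac4{1+X}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the bounds for $P$.} In this step primes denote derivatives in $s=r^2$. For $b\in\{1,3\}$ and $B=1+b$, define a decreasing function $X_b(s)$ parametrically by
\[
 X_b=\frac v{B-bv},\qquad s=\frac{B(1-v)(1+3v)}v,\qquad 0<v\leq1 .
\]
Then $sX_b/(1-X_b)=1+3v$, which equals $P_-(X_b)$ for $b=1$ and $P_+(X_b)$ for $b=3$. It therefore suffices to prove $X_1\leq X\leq X_3$.

Differentiation gives $X_b'=-X_b^2/(1+3v^2)$ and
\begin{gather*}
 \mathcal R_b:=2s^2X_b''-sX_b+(1+X_b)^2(1-X_b)=\frac{X_b(1-X_b)^2}{B(1+3v^2)^3}\,q_b,\\
 q_b=4(1+3v)^2(B+3bv^3)-(B+3bB-3b^2v)(1+3v^2)^3 .
\end{gather*}
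We have $q_1\geq0\geq q_3$, because
\begin{align*}
 q_1&=3v(1-v)(17+17v+30v^2-18v^3+45v^4-27v^5),\\
 q_3&=-3(1-v)\bigl[(8-33v+35v^2)+v^2(4-54v+183v^2)+v^4(51-117v+243v^2)\bigr],
\end{align*}
and the three quadratics have negative discriminant. Set $\phi=X-X_b$ and $\psi=f^2-1-2X_b'+(1-X_b^2)/s$. Then $\phi(0)=0$, $\psi(\infty)=0$, and \eqref{eq:system} gives
\[
 2s\phi'=-(X+X_b)\phi+s\psi,\qquad s\psi'=f^2\phi+X_b\psi-\mathcal R_b/s .
\]
Let $b=3$ and suppose that $\phi$ is positive somewhere. At some point both $\phi$ and $\phi'$ are positive, and hence so is $\psi$. From that point on, the system keeps $\phi$ and $\psi$ positive and $\psi$ increasing. This contradicts $\psi(\infty)=0$. For $b=1$ the same argument applies to $(-\phi,-\psi)$.

\emph{Step 2: the bounds for $z$.} We have $N=zX\xi$, and \eqref{eq:system} gives
\[
 \dot P=(2-z)P,\qquad \dot N=2N+2\xi\bigl((1+X)^2-P\bigr).
\]
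Let $z_0(X)$ be $2$ or $z_+$. With primes now denoting derivatives in $X$, put $N_0=z_0X\xi$ and $P_0=(1+X)^2+\frac12z_0X(2+N_0')$. Then $\phi=N-N_0$ and $\psi=\log(P_0/P)$ satisfy
\begin{equation}\label{eq:z-system}
 \dot\phi=(2+N_0')\phi+2\xi(P_0-P),\qquad \dot\psi=z\Bigl(1-X\xi\frac{P_0'}{P_0}\Bigr)-2 .
\end{equation}
Here $\phi(0)=0$ and $2+N_0'=O(r^2)$ at the origin, while $\psi(\infty)=0$ by Step~1.

For $z_0=z_+$ we have $P_0=(1+X)^2+4X\xi(3+X)/(1+X)^3$ and
\[
 (1+X)^4(P_0-2XP_0')=\xi(1-9X+70X^2+46X^3+17X^4+3X^5)\geq0 .
\]
Hence $\phi>0$ implies $\dot\psi\geq\frac12z(1+X)-2>0$. Suppose that $\phi$ is positive somewhere. Gronwall's inequality, applied to the first equation in \eqref{eq:z-system} on a component of $\{\phi>0\}$, gives a point where $\phi>0$ and $\psi>0$. From there on both stay positive and $\psi$ increases, a contradiction.

For $z_0=2$ we have $P_0=1+6X-3X^2$, so $0<X\xi P_0'/P_0<1$. Hence $\phi<0$ implies $\dot\psi<0$, and the same argument applies to $(-\phi,-\psi)$.
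\end{proof}

In particular, $X$ decreases strictly from $1$ to $0$. Since $P\geq P_->(1+X)^2$, the function $g$ decreases strictly from $\frac12$ to $0$.

\subsection{The weights}

The second variation will involve
\begin{equation}\label{eq:AG}
 A=2X^2f^4,\qquad G=A+2f^2\bigl(r^2g^2+(2X-1)g-2X\beta\bigr).
\end{equation}
Both are integrable with respect to $\dd t$. Let $\sigma=X-0.1$, and let $r_1$ be the radius at which $\sigma=0$. We shall use the multipliers
\[
 w=\frac34\Bigl(g-\frac1{120}\Bigr)_+,\qquad W=wf^2,\qquad
 Y=\frac{\sigma_+}{24}+\frac{\sigma_+^2}2+\frac{\sigma_+^3}4 .
\]

\begin{proposition}\label{prop:weights}
We have $w>0$ on $(0,r_1]$, and the following inequalities hold.
\begin{enumerate}
\item[(i)] $G\leq1.25A$ everywhere, and $G\leq-0.8A$ for $r\geq r_1$.
\item[(ii)] $r^2f^4w-\frac12f^2(\ddot w+2X\dot w)\leq2A-G$ wherever $w>0$.
\item[(iii)] $G+0.4A\leq3W$.
\item[(iv)] $W+G+0.4A\leq-\dot Y$ for $r\neq r_1$, and $r^2Y^2<w(4XY-\dot Y+W)$ for $r<r_1$.
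\item[(v)] For $r<r_1$,
\[
 \tfrac58(G+1.4A)\leq3.8(X+0.02)^2\xi N,\qquad WN\geq0.76\,\xi^2\bigl((X+0.02)^3-0.12^3\bigr).
\]
\item[(vi)] $\int A\dd t\geq\frac16$ and $\int_{r>r_1}A\dd t\leq\frac1{180}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat $P$ and $z$ as independent variables in the rectangle \eqref{eq:region}. Each pointwise claim will be reduced to polynomial inequalities; those that are not immediate involve $p_1,\dots,p_8$, which are listed at the end of the proof. Put
\[
 E=P-X-X^2-zX^2,\qquad D=z^2X\xi+(2X-1)z-2 .
\]
Then $D$ is convex in $z$, and
\[
 f^2=\frac EP,\quad g=\frac{zX^2}P,\quad r^2=\frac{\xi P}X,\quad
 A=2f^2g\,\frac Ez,\quad G=2f^2g\,\frac{E+D}z .
\]
The values at the corners of the rectangle are
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{c|c|c|c}
 & D/\xi & E/\xi\ \text{ at }P_- & E/\xi\ \text{ at }P_+\\ \hline
 z=2 & -4\xi & \dfrac{1+7X+3X^2}{1+X} & \dfrac{1+15X+9X^2}{1+3X}\\
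 z=z_+ & \dfrac{2(5X-3)}{(1+X)^2} & \dfrac{1+7X+X^2}{1+X} & \dfrac{1+16X+22X^2+3X^3}{(1+X)(1+3X)}
\end{array}
\]
The corner $(P_-,z_+)$ gives $f^2\geq\xi(1+X^2/(1+7X))\geq\xi$, and $z\geq2$ gives $N\geq2X\xi$. For $\sigma\geq0$ we also have
\begin{equation}\label{eq:lower}
\begin{gathered}
 f^2\geq\xi(1+\sigma/8),\qquad g\geq2X^2/P_+\geq g_1:=0.01+0.18\sigma+0.4\sigma^2,\\
 w\geq w_1:=0.00125+0.135\sigma+0.3\sigma^2>0 .
\end{gathered}
\end{equation}
Here we used $8X^2-\sigma(1+7X)=X^2-0.3X+0.1>0$ and $(1+15X)(2X^2/P_+-g_1)=0.1(X-0.2)^2$. For $\sigma\leq0$, monotonicity in $X$ and $2\leq z\leq4$ give
\begin{equation}\label{eq:tail}
 E\leq P_+-X-3X^2<1.8,\qqu D\leq0.09z^2-0.8z-2\leq-3.24 .
\end{equation}

(i) The first claim is $4D\leq E$. By convexity it suffices to take $P=P_-$ and $z\in\{2,z_+\}$. For $z=2$ it is clear. For $z=z_+$ it reads $25-32X+8X^2+X^3\geq0$, and this polynomial decreases to $2$ on $[0,1]$. The second claim is $D+1.8E\leq0$, which follows from \eqref{eq:tail}.

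(ii) We have
\[
 r^2f^2g-\tfrac12(\ddot g+2X\dot g)=\frac{2A-G}{f^2}+r^2\bigl((g-\beta)^2+\beta^2\bigr),
\]
since by \eqref{eq:system} both sides equal $2X^2-r^2g^2-2X(1+X)g+2\xi(1+X)^2\beta$. Therefore (ii) is equivalent to
\[
 E-D+\frac{\xi PE}{80X^3}-\frac{3\xi}{2X}\bigl((zX-1)^2+1\bigr)\geq0 .
\]
The left side increases with $P$ and is concave in $z$. Multiplied by $80X^3(1+X)^2/\xi$, it equals $p_1$ at $(P_-,2)$ and $p_2$ at $(P_-,z_+)$.

(iii) By (i) we may assume that $\sigma\geq0$. We claim that
\begin{equation}\label{eq:upper}
 1.4E+D\leq5.1\,z\xi\sigma .
\end{equation}
It suffices to take $P=P_+$ and $z\in\{2,z_+\}$. At these corners, $5.1\sigma-(1.4E+D)/(z\xi)$ equals $p_3/(1+3X)$ and $p_4/(4(1+X)(1+3X))$, respectively. By \eqref{eq:upper}, \eqref{eq:lower}, and $\xi\sigma\leq0.45^2$,
\[
 f^{-2}(3W-G-0.4A)\geq g_1(2.25-10.2\,\xi\sigma)-\tfrac3{160}=p_5 .
\]

(iv) First let $\sigma<0$. If $w=0$, use (i). If $w>0$, then \eqref{eq:tail} and $P/X^2\geq100$ give
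\[
 \frac{z(W+G+0.4A)}{f^2g}=\frac{3z}4-\frac P{160X^2}+2.8E+2D\leq0.18z^2-0.85z+0.415<0
\]
for $2\leq z\leq4$.

Now let $\sigma>0$. We have
\begin{equation}\label{eq:monotone}
 D+\tfrac38z\leq1.4(X+X^2+zX^2).
\end{equation}
Indeed, for $z=2$ this is $3.25-6.6X+8.2X^2\geq0$, and for $z=z_+$ it follows from $4.5-16.1X+19.8X^2\geq0$. Since $W\leq\frac34f^2g$,
\[
 \frac{W+G+0.4A}N\leq\frac{2X}{\xi z}\cdot\frac EP\cdot\frac{(1.4E+D+\frac38z)_+}P .
\]
The last two factors are nondecreasing in $P$, by \eqref{eq:monotone}. We put $P=P_+$, use \eqref{eq:upper} in the last factor, and bound $E/P$ by its value at $z=2$. The result is
\[
 \frac{X(1+3X)(1+15X+9X^2)}{(1+15X)^2}(0.75+10.2\,\xi\sigma)=Y_\sigma-\frac{p_6}{(1+15X)^2},
\]
where $Y_\sigma=\mathrm dY/\mathrm d\sigma$. Since $-\dot Y=NY_\sigma$, the first inequality follows. For the second, note that $r^2\leq\xi P_+/X\leq2X\xi/g_1$ and $\xi(1+X)\leq1$. Hence
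\[
 \frac{g_1}\xi\bigl[w(4XY-\dot Y+W)-r^2Y^2\bigr]
 \geq g_1w_1\bigl[4X(1+X)Y+2XY_\sigma+w_1\bigr]-2XY^2=p_7 .
\]

(v) We have
\[
 \frac{(G+1.4A)_+}N=\frac{2X}\xi\cdot\frac EP\cdot\frac{(2.4E+D)_+}{zP},
\]
and by \eqref{eq:monotone} we may again put $P=P_+$. The concave function $P_+-X-X^2$ exceeds $1.8$ on $[0.1,1]$, so $k:=2.4(P_+-X-X^2)-2>2$. The value of $(2.4E+D)/z$ at $z$ minus its value at $2$ is $(z-2)(X\xi-k/(2z))\leq0$. Thus we may also put $z=2$, and then
\[
 3.8(X+0.02)^2-\frac{5(G+1.4A)}{8\xi N}\geq3.8(X+0.02)^2-\frac{X(1+15X+9X^2)(21X^2+17.5X-1)}{(1+15X)^2}.
\]
The right side is $p_8/(1+15X)^2$. Next, \eqref{eq:lower} gives $WN\geq2X\xi^2(1+\sigma/8)w_1$, and
\begin{align*}
 &2X(1+\sigma/8)w_1-0.76\bigl((X+0.02)^3-0.12^3\bigr)\\
 &\qquad=0.00025-0.00330075\sigma+0.0600875\sigma^2-0.11875\sigma^3+0.075\sigma^4\\
 &\qquad\geq0.003\sigma^2(5\sigma-4)^2+(0.00025-0.0034\sigma+0.012\sigma^2)>0 .
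\end{align*}

(vi) Since $A\dd t=\frac12X\dd(f^4)$, integration by parts gives $\int A\dd t=\frac12\int_0^1f^4\dd X\geq\frac12\int_0^1\xi^2\dd X=\frac16$. Moreover,
\[
 \int_{r>r_1}A\dd t=\int_0^{0.1}\frac AN\dd X\leq\int_0^{0.1}\frac X\xi\dd X\leq\frac1{180}.
\]

It remains to check that $p_1,\dots,p_4>0$ for $0<X<1$ and that $p_5,\dots,p_8>0$ for $0.1<X<1$. Expansion gives
\begin{align*}
 p_1&=1+13X-202X^2+369X^3+1179X^4-560X^6\\
    &\geq X(17X-3)^2(2.6+3.8X-0.75X^2-2X^3)+[1-10.4X+29X^2],\\
 p_2&=1+13X-204X^2+997X^3-1367X^4+640X^5+80X^6\\
    &\geq X(4-28X+25X^2)^2+[1-3X+20X^2],\\
 p_3&=[0.79-2.93X+3X^2],\\
 p_4&=2.56-3.56X-7.72X^2+26.2X^3-4.2X^4\\
    &\geq5X(2X-1)^2+4.2X^3\xi+[2.56-8.56X+12X^2],\\
 p_5&=0.00375+0.3132\sigma-0.6504\sigma^2-1.836\sigma^3+4.08\sigma^4\\
    &\geq\sigma(7\sigma-3)^2(0.03+0.083\sigma)+\sigma[0.0432-0.1374\sigma+0.18\sigma^2],\\
 p_6&\geq1.5\sigma+7.5\sigma^2-32\sigma^3-81\sigma^4+413\sigma^5\\
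    &\geq1.5\sigma+\sigma^2(4\sigma-1)^2(7.4+25\sigma),\\
 p_7&\geq0.0059\sigma^3-0.0028\sigma^4-0.109\sigma^5+0.37\sigma^6\\
    &\geq0.04\sigma^4(3\sigma-1)^2+\sigma^3[0.0059-0.0428\sigma+0.131\sigma^2],\\
 p_8&=0.00152+1.1976X+6.202X^2-126.3X^3+382.5X^4-189X^5\\
    &\geq X^2(13X-3)^2(1.74-1.125X)+X[1.19-9.46X+19.5X^2].
\end{align*}
Every inequality in this list holds coefficient by coefficient, and every quadratic in square brackets has negative discriminant.
\end{proof}

\section{Stable solutions}\label{sec:stable}

Until the end of the proof of Theorem~\ref{thm:main}, $u$ is a stable solution of \eqref{eq:GL} with $u(0)=0$.

\subsection{The quotient and the deficit}

Set
\[
 m=\frac uf,\qquad \mu=|m|^2-1,\qquad M=\av\mu .
\]
The map $m$ is smooth in $(r,\theta)\in[0,\infty)\times S^1$, with $m(0,\theta)=\nabla u(0)e_r/f'(0)$. By \eqref{eq:GL} and \eqref{eq:f},
\begin{equation}\label{eq:m}
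 \ddot m+2X\dot m+m_{\theta\theta}+m=r^2f^2\mu\,m .
\end{equation}
Theorem~\ref{thm:schwarz} says that $M\leq0$, or equivalently $\|m\|\leq1$.

Write $m=m_0+m_1+m_2$, where $m_0=\av m$, the term $m_1$ is the part spanned by $\cos\theta$ and $\sin\theta$, and $m_2$ contains the higher modes. Then
\begin{equation}\label{eq:Z}
 Z:=\|m_\theta\|^2-\|m\|^2\geq3\|m_2\|^2-|m_0|^2 .
\end{equation}

\begin{lemma}\label{lem:deficit}
We have
\[
 \int(2A-G)(-M)\dd t\geq\int W\bigl(\|\dot m\|^2+Z+r^2f^2\|\mu\|^2\bigr)\dd t .
\]
\end{lemma}

\begin{proof}
Multiplying \eqref{eq:m} by $m$ and averaging gives
\begin{equation}\label{eq:M}
 \tfrac12(\ddot M+2X\dot M)-r^2f^2M=\|\dot m\|^2+Z+r^2f^2\|\mu\|^2 .
\end{equation}
The set $\{w>0\}$ is a bounded interval $[0,r_2)$. Multiply \eqref{eq:M} by $W$ and integrate by parts twice. The left side becomes
\[
 \int_0^{r_2}\bigl[r^2f^4w-\tfrac12f^2(\ddot w+2X\dot w)\bigr](-M)\dd t-\tfrac12\bigl(f^2\dot wM\bigr)(r_2^-).
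\]
There is no contribution from the origin, since $f(0)=0$. The conclusion follows from $M\leq0$, $\dot w\leq0$, and Proposition~\ref{prop:weights}(i),(ii).
\end{proof}

\subsection{The second variation}

Call a real $2\times2$ matrix $L$ \emph{normalized} if $\operatorname{tr}(LL^\top)=2$. For such a matrix, put
\[
 \ell=Le_r,\qquad \Theta=LL^\top-I .
\]
The matrix $\Theta$ is symmetric and traceless. If its eigenvalues are $\pm\tau$ with $\tau\geq0$, then
\begin{equation}\label{eq:ell}
 \|\ell\|=1,\qquad \|\Theta\ell\|=\tau,\qquad \av{\ell,\Theta\ell}=\tau^2 .
\end{equation}

\begin{lemma}\label{lem:test}
For every normalized $L$ and every $c\in\R$,
\[
 \int(2A-G)(-M)\dd t\leq\int\bigl(G\|m-c\ell\|^2-A\av{m,\Theta m}\bigr)\dd t .
\]
Moreover, $\int G\dd t\geq0$.
\end{lemma}

\begin{proof}
Let $a(r)$ and $b(r)/r$ be smooth, even, and compactly supported. For $j=1,2$, put $\varphi_j=bx_j/r$ and $v_j=aLe_j+\varphi_ju$. With $h=1-|u|^2$,
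\[
 Q_u(Jv_j)=\int\bigl(|\nabla v_j|^2-h|v_j|^2+2a^2(u\cdot JLe_j)^2\bigr)\dd x .
\]
Using $-\Delta u=hu$ and integrating by parts, we find
\begin{gather*}
 \int\bigl(|\nabla(\varphi_ju)|^2-h\varphi_j^2|u|^2\bigr)\dd x=\int|u|^2|\nabla\varphi_j|^2\dd x,\\
 \int\bigl(\nabla(aLe_j)\cdot\nabla(\varphi_ju)-ha\varphi_j\,u\cdot Le_j\bigr)\dd x
 =\int(2\nabla a\cdot\nabla\varphi_j+a\Delta\varphi_j)\,u\cdot Le_j\dd x .
\end{gather*}
Also $\sum_j(u\cdot JLe_j)^2=|u|^2-u\cdot\Theta u$, because $J\Theta J^\top=-\Theta$. Therefore
\begin{equation}\label{eq:sum}
\begin{aligned}
 \sum_{j=1}^2Q_u(Jv_j)=\int\Bigl[&2a'^2+a^2\bigl(4|u|^2-2-2u\cdot\Theta u\bigr)+\Bigl(b'^2+\frac{b^2}{r^2}\Bigr)|u|^2\\
 &+2\Bigl(2a'b'+a\Bigl(b'+\frac br\Bigr)'\Bigr)u\cdot\ell\Bigr]\dd x .
\end{aligned}
\end{equation}

Take $a=\chi(r/R)f'$ and $b=c\chi(r/R)r\beta$, where $\chi$ is a cutoff equal to $1$ near $0$. By \eqref{eq:system}, $(r\beta)'=g-\beta$ and $f''=-f(g+X\beta)$. Both $\beta$ and $g$ are $O(r^{-2})$, and $g'=O(r^{-3})$. Together with \eqref{eq:f-infinity} and $|u|\leq1$, this allows us to let $R\to\infty$ in \eqref{eq:sum}. Furthermore, $2r^2f^2f'^2=A$ and
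\[
 -r^2f\bigl(2f''(g-\beta)+f'g'\bigr)=2f^2\bigl[r^2(g+X\beta)(g-\beta)+X^2-X(1+X)^2\beta\bigr]=G .
\]
Stability thus gives
\begin{equation}\label{eq:stability}
 0\leq I_1+c^2I_3+\int\bigl(2AM-A\av{m,\Theta m}-2cG\av{m,\ell}\bigr)\dd t,
\end{equation}
where we used $\|m\|\leq1$ in the term with $c^2$, and
\begin{gather*}
 I_1=\int\bigl(2f''^2+(4f^2-2)f'^2\bigr)r\dd r,\qquad I_2=\int G\dd t,\\
 I_3=\int f^2\bigl((g-\beta)^2+\beta^2\bigr)r\dd r .
\end{gather*}

We claim that $I_1=I_2=I_3$. The same computation with $u=U$ and $L=I$ gives
\[
 \sum_{j=1}^2Q_U\bigl(J(\alpha f'e_j+c\beta x_jU)\bigr)=2\pi(\alpha^2I_1-2\alpha cI_2+c^2I_3).
\]
These fields are $O(r^{-1})$ and their gradients are $O(r^{-2})$. At $\alpha=c=1$ they equal $\partial_2U$ and $-\partial_1U$, which solve the linearized equation. Integration by parts shows that $(1,1)$ is a critical point of the right side, and this proves the claim.

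Hence $I_2\geq0$, and we may replace $I_1+c^2I_3$ by $(1+c^2)\int G\dd t$ in \eqref{eq:stability}. It remains to note that $1+c^2-2c\av{m,\ell}=\|m-c\ell\|^2-M$.
\end{proof}

\subsection{Estimates for the low modes}

We need a known weighted Poincar\'e inequality \cite{CP}. Let $p$ be a positive integrable density on a bounded interval $(s_0,s_1)$, with barycenter $s_*$. Every $C^1$ map $q$ from this interval to a Euclidean space satisfies
\begin{equation}\label{eq:poincare}
 \min_y\int_{s_0}^{s_1}|q-y|^2p\dd s\leq\int_{s_0}^{s_1}|q'|^2F\dd s,
 \qquad F(s)=\int_s^{s_1}(s'-s_*)p(s')\dd s' .
\end{equation}
Indeed, the left side is $(\int p)^{-1}\iint_{s<s'}|q(s')-q(s)|^2p(s)p(s')$. One then uses $|q(s')-q(s)|^2\leq(s'-s)\int_s^{s'}|q'|^2$ and Fubini's theorem.

\begin{lemma}\label{lem:mode-one}
There are $c\in\R$ and a normalized $L$ with $\tau\leq0.4$ such that
\[
 \int\bigl(G\|m_1-c\ell\|^2-A\av{m_1,\Theta m_1}\bigr)\dd t\leq\int W\|\dot m_1\|^2\dd t .
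\]
\end{lemma}

\begin{proof}
Let $A_*=(G+1.4A)_+/2.65$ for $r<r_1$, and $A_*=0$ otherwise. By Proposition~\ref{prop:weights}(i),
\begin{equation}\label{eq:split}
 0\leq A_*\leq A,\qquad G\leq1.25A_*-1.4(A-A_*)\qquad\text{for }r<r_1 .
\end{equation}
By parts (i) and (vi) of the same proposition, together with $\int G\dd t\geq0$,
\begin{equation}\label{eq:mass}
 \int A_*\dd t\geq\frac1{2.65}\Bigl(\frac{1.4}6-\frac{0.6}{180}\Bigr)>\frac1{15}.
\end{equation}

Let $\bar m$ be the mean of $m_1(r,\cdot)$ with respect to $A_*\dd t$, and let $\lambda=\|\bar m\|^2$. By the singular value decomposition, there are $O_1,O_2\in O(2)$ and $\alpha\in[0,1]$ with
\[
 \bar m=\sqrt\lambda\,O_1\diag\bigl(\sqrt{1+\alpha},\sqrt{1-\alpha}\bigr)O_2\,e_r .
\]
We choose
\[
 \tau=0.4\alpha,\qquad L=O_1\diag\bigl(\sqrt{1+\tau},\sqrt{1-\tau}\bigr)O_2,\qquad c=\av{\bar m,\ell}.
\]
Then $\av{\bar m,\Theta\bar m}=0.4\lambda\alpha^2$, $c^2\leq\lambda$, and
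\[
 \|\bar m-c\ell\|^2=\frac\lambda2\Bigl(1-\alpha\tau-\sqrt{(1-\alpha^2)(1-\tau^2)}\Bigr)\leq0.3\lambda\alpha^2 .
\]

For $\kappa\in\R$, put $T_\kappa=\kappa\|m_1-c\ell\|^2-\av{m_1,\Theta m_1}$. With $d=\|m_1-c\ell\|$, \eqref{eq:ell} gives
\[
 T_\kappa\leq(\kappa+0.4)d^2+2|c|\tau d-c^2\tau^2 .
\]
Hence $T_{-1.4}\leq0$ and $T_{-0.8}\leq1.5c^2\tau^2\leq0.24\lambda\alpha^2$. By \eqref{eq:split} and Proposition~\ref{prop:weights}(i), the integral in the statement is at most
\[
 \int A_*T_{1.25}\dd t+\int_{r>r_1}AT_{-0.8}\dd t .
\]
We expand the first term about $\bar m$, so that the mixed terms integrate to zero. By \eqref{eq:mass} and Proposition~\ref{prop:weights}(vi), the sum is at most
\[
 1.65\int A_*\|m_1-\bar m\|^2\dd t+\lambda\alpha^2\Bigl(-\frac{0.025}{15}+\frac{0.24}{180}\Bigr).
\]
The last term is nonpositive.

Now use $X\in(0.1,1)$ as the variable, so that $\dd t=|\mathrm dX|/N$. Since $1.65/2.65<5/8$, Proposition~\ref{prop:weights}(v) gives $1.65A_*/N\leq p:=3.8s^2\xi$, where $s=X+0.02\in(0.12,1.02)$. For this density, the function $F$ in \eqref{eq:poincare} is
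\[
 F=0.76\,\xi^2\bigl[s^3-k(1.02^2+2.04s+3s^2)\bigr],
\]
where $k>0$ is fixed by $F=0$ at $s=0.12$. Thus $F\leq0.76\,\xi^2(s^3-0.12^3)\leq WN$. Since $\bar m$ minimizes $y\mapsto\int A_*\|m_1-y\|^2\dd t$, inequality \eqref{eq:poincare} yields
\[
 1.65\int A_*\|m_1-\bar m\|^2\dd t\leq\int_{0.1}^1WN\|\partial_Xm_1\|^2\dd X\leq\int W\|\dot m_1\|^2\dd t .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mode-zero}
There is a continuous function $\vartheta\colon(0,r_1)\to(0,1)$ such that
\[
 \int(W+G+0.4A)|m_0|^2\dd t\leq\int W|\dot m_0|^2\dd t+\int_{r<r_1}\vartheta\,Wr^2f^2\|\mu\|^2\dd t .
\]
If $\mu=0$ for $r<r_1$, then $m_0=0$ for $r<r_1$.
\end{lemma}

\begin{proof}
Averaging \eqref{eq:m} gives $\ddot m_0+2X\dot m_0+m_0=r^2f^2\av{\mu m}$. Both $m_0$ and $\dot m_0$ vanish at $r=0$, because $m$ is smooth and $m(0,\cdot)$ is a first harmonic. Multiplying by $2Y\dot m_0$ and integrating, we obtain
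\begin{equation}\label{eq:zero-identity}
 \int\bigl[-\dot Y|m_0|^2+(4XY-\dot Y)|\dot m_0|^2\bigr]\dd t=\int2Yr^2f^2\av{\mu m}\cdot\dot m_0\dd t .
\end{equation}
This proves the last assertion, since $\dot Y<0$ on $(0,r_1)$.

Next, $|\av{\mu m}|\leq\|\mu\|$ because $\|m\|\leq1$. For $r<r_1$, the integrand on the right of \eqref{eq:zero-identity} is therefore at most
\[
 (4XY-\dot Y+W)|\dot m_0|^2+\vartheta\,Wr^2f^2\|\mu\|^2,
 \qquad \vartheta=\frac{r^2Y^2}{w(4XY-\dot Y+W)} .
\]
Proposition~\ref{prop:weights}(iv) completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $a=0$. Apply Lemma~\ref{lem:test} with the $L$ and $c$ of Lemma~\ref{lem:mode-one}. The matrix $\Theta$ is constant, so it does not couple different Fourier modes. Since $\tau\leq0.4$,
\[
 \int(2A-G)(-M)\dd t\leq\int\bigl[(G+0.4A)(|m_0|^2+\|m_2\|^2)+W\|\dot m_1\|^2\bigr]\dd t .
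\]
By Lemma~\ref{lem:deficit} and \eqref{eq:Z}, the left side is at least
\[
 \int W\bigl(|\dot m_0|^2+\|\dot m_1\|^2+3\|m_2\|^2-|m_0|^2+r^2f^2\|\mu\|^2\bigr)\dd t .
\]
The terms in $m_1$ cancel, and those in $m_2$ may be dropped by Proposition~\ref{prop:weights}(iii). Lemma~\ref{lem:mode-zero} then gives
\[
 \int_{r<r_1}(1-\vartheta)Wr^2f^2\|\mu\|^2\dd t\leq0 .
\]
Hence $\mu=0$ for $r<r_1$, and so $m_0=0$ there. It follows that $Z\geq0$ on this interval, and \eqref{eq:M} forces $\dot m=0$. Thus $m=Oe_r$ for $r<r_1$, where $O=\nabla u(0)/f'(0)$. Since $|m|=1$, the matrix $O$ is orthogonal. We have shown that $u=OU$ in $B_{r_1}$. Solutions of \eqref{eq:GL} are real analytic, so $u=OU$ in $\R^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $u_n$ be stable solutions in $B_n$ with $u_n(0)\to0$. By Lemma~\ref{lem:bound} and interior estimates, a subsequence converges in $C^2_{\mathrm{loc}}$ to an entire solution vanishing at the origin. The limit is stable, so it equals $OU$ by Theorem~\ref{thm:main}. Since $U$ vanishes only at $0$ and $\nabla U(0)$ is invertible, $u_n$ has exactly one zero in $B_R$ for large $n$ along the subsequence, and this zero is nondegenerate. Both assertions follow by contradiction.
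\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
(1) Let $\delta_0=1/K$, where $K$ corresponds to $R=\eta=1$ in Corollary~\ref{cor:local}. If $|u|<\delta_0$ somewhere, then $u$ has a zero, and Theorem~\ref{thm:main} applies.

(2) A solution of finite Morse index is stable outside a compact set. Let $u(a)=0$, and let $T\neq0$ be a period of $|u|$. All the points $a+nT$, $n\in\mathbb N$, are zeros of $u$. For large $n$, this contradicts Corollary~\ref{cor:local} applied at $a+nT$ with $R>|T|$.

(3) Let $\kappa=(1+c^2/4)^{1/2}$, and define $u$ by $\kappa u(\kappa x)=e^{icx_1/2}\psi(x)$. Then $u$ solves \eqref{eq:GL}. The same substitution turns the second variation of the action,
\[
 \int\bigl(|\nabla\zeta|^2-c\,\zeta\cdot i\partial_1\zeta-(1-|\psi|^2)|\zeta|^2+2(\psi\cdot\zeta)^2\bigr)\dd x,
\]
into a positive multiple of $Q_u$. Since $|u|\to1/\kappa<1$ at infinity, $u$ is not a standard vortex. It has a zero, so it is unstable.
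\end{proof}

\begin{remark}\label{rem:LZ}
Let $u$ be a stable solution satisfying \eqref{eq:limit}. If $u$ has a zero, it is a standard vortex by Theorem~\ref{thm:main}. Otherwise its degree at infinity is zero. By \cite[Theorem~1.1]{CWYY}, \eqref{eq:limit} implies $\int(1-|u|^2)^2<\infty$, and by \cite{BMR} a solution of degree zero with this property is constant. This recovers \cite[Theorem~1.1]{LZ} without interval arithmetic.
\end{remark}

\end{document}
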